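\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}\def\E{\mathbb E}\def\bP{\mathbb P}\def\I{\mathbb I}
\def\tr{\operatorname{tr}}\def\dif{\mathrm d}\def\e{\mathrm e}\def\1{\mathbf 1}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cF{\mathcal F}
\def\cI{\mathcal I}\def\cK{\mathcal K}\def\cQ{\mathcal Q}\def\cV{\mathcal V}
\def\sL{\mathscr L}\def\fp{\mathfrak p}\def\eps{\varepsilon}\def\ve{\mathsf v}
\allowdisplaybreaks

\begin{document}

\title[The critical exponent in Krylov's estimate]{The order of the critical exponent in Krylov's estimate for Kolmogorov type hypoelliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

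\begin{abstract}
Let
$$
\sL_t=\mbox{$\sum_{j=2}^n$}x_j\cdot\nabla_{x_{j-1}}+\tfrac12\tr\big(a(t,x)\nabla^2_{x_n}\big)
$$
on $\R^{nd}$, where $a$ is merely measurable, and let $Q=n^2d+2$ be the homogeneous dimension. We prove Krylov's occupation estimate and the Aleksandrov maximum principle for $\sL_t$ in $L^p$ for all $p\geq C_0Q\log Q$. They hold in determinant form, with no ellipticity bounds and with absolute constants. We also show that the logarithm is necessary: there are uniformly elliptic coefficients for which Krylov's estimate fails whenever $p<c_0Q\log n$. Thus for each fixed $d$ the critical exponent has the exact order $Q\log Q$, and no multiple of the homogeneous dimension is admissible for all chains.

\bigskip\noindent
\textbf{Keywords}: Kolmogorov operators, Krylov's estimate, Aleksandrov maximum principle, measurable coefficients

\noindent
\textbf{AMS 2020 Mathematics Subject Classification:} 35H10, 35B50, 35K70, 60H30
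\end{abstract}

\maketitle

\section{\bf Introduction}

Fix integers $n\geq2$ and $d\geq1$, and write the points of $\R^{nd}$ as $x=(x_1,\dots,x_n)$ with $x_j\in\R^d$. This paper is about the operator
\begin{equation}\label{L}
\sL_t:=\tfrac12\tr\big(a(t,x)\nabla^2_{x_n}\big)+Ax\cdot\nabla,\qquad Ax:=(x_2,\dots,x_n,0),
\end{equation}
where the symmetric $d\times d$ matrix $a(t,x)\geq0$ is measurable in all variables. Its probabilistic counterpart is the It\^o process
\begin{equation}\label{X}
\dif X_t=AX_t\dif t+(0,\dots,0,\dif V_t),\qquad \dif V_t=b_t\dif t+\sigma_t\dif W_t,\qquad a_t:=\sigma_t\sigma_t^*.
\end{equation}
Here $W$ is a Brownian motion and $b,\sigma$ are progressively measurable. The natural dilation $(t,x)\mapsto(r^2t,r^{2n-1}x_1,\dots,r^3x_{n-1},rx_n)$ has Jacobian $r^Q$, where
$$
Q:=n^2d+2 .
$$

The basic tool for measurable coefficients is Krylov's estimate
\begin{equation}\label{Kr}
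\E\int_0^1f(t,X_t)\dif t\leq C\|f\|_p,\qquad f\geq0,
\end{equation}
where $\|\cdot\|_p$ is the norm of $L^p(\R^{1+nd})$. Call $p$ \emph{admissible} if, for every $\kappa\geq1$, \eqref{Kr} holds with some $C=C(n,d,p,\kappa)$ for all processes \eqref{X} with
\begin{equation}\label{Ell}
b=0,\qquad\kappa^{-1}\I\leq a_t\leq\kappa\I .
\end{equation}
The \emph{critical exponent} $p_*(n,d)$ is the infimum of the admissible $p$. In the nondegenerate case $n=1$, Krylov \cite{Kr} proved that $d+1$ is admissible. His estimate carries a power of $\det a_t$ as a weight and then requires no ellipticity. Our first result is an estimate of this kind for every $n$.

\begin{theorem}\label{Main}
There is an absolute constant $C_0$ with the following property. Let $X$ be given by \eqref{X}, and suppose that
$$
\mathbb A:=\E\int_0^1\tr a_t\,\dif t<\infty,\qquad\mathbb B:=\E\int_0^1|b_t|\dif t<\infty .
$$
Then for every finite $p\geq C_0Q\log Q$ and every Borel $f\geq0$,
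\begin{equation}\label{main}
\E\int_0^1(\det a_t)^{\frac1{4d}}f(t,X_t)\dif t\leq C_0\Big(\frac{\mathbb A+\mathbb B^2}d\Big)^{\frac14-\frac{nd}{2p}}\|f\|_p .
\end{equation}
\end{theorem}

Under \eqref{Ell} this gives \eqref{Kr} with $C=C_0\sqrt\kappa$. Scaling forces only $p\geq Q/2$, and the case $n=1$ suggests that $p_*$ is close to $Q$. Our second result shows that it is not.

\begin{theorem}\label{Low}
There is an absolute constant $c_0>0$ such that for $p<c_0Q\log n$ and $\kappa=2n^2$, no constant $C$ makes \eqref{Kr} true for all processes satisfying \eqref{Ell}. This remains so if only Markov coefficients $a_t=a(t,X_t)$, smooth in $x$, are allowed.
\end{theorem}

Together the two theorems give
\begin{equation}\label{both}
c_0\,Q\log n\leq p_*(n,d)\leq C_0\,Q\log Q .
\end{equation}
Hence $p_*(n,d)\asymp Q\log Q$ for each fixed $d$, and more generally when $d$ is at most a fixed power of $n$. For $d$ much larger than $n$ the two sides of \eqref{both} differ by a factor of order $\log d/\log n$, and we do not close this gap.

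One reason to want \eqref{Kr} is the $n$th order stochastic equation
\begin{equation}\label{SDE}
\dif Y^{(n-1)}_t=b(t,Y_t,\dots,Y_t^{(n-1)})\dif t+\sigma(t,Y_t,\dots,Y_t^{(n-1)})\dif W_t
\end{equation}
with rough coefficients, which motivated the $L^p$-theory of Chen and Zhang \cite{CZ}. Another is the maximum principle. Let $\mathcal O:=(0,1)\times\{\max_j|x_j|<1\}$. Let $\partial'\mathcal O$ consist of the boundary points at which $t=1$, or $|x_n|=1$, or $|x_j|=1$ and $x_j\cdot x_{j+1}\geq0$ for some $j<n$.

\begin{corollary}\label{Cor}
{\rm(i)} Let $a(t,x)$ be positive definite at each point, $f\geq0$ and $C_0Q\log Q\leq p<\infty$. If $u\in C^2(\overline{\mathcal O})$ and $\partial_tu+\sL_tu\geq-(\det a)^{1/(4d)}f$ a.e.\ in $\mathcal O$, then
$$
\sup_{\mathcal O}u\leq\sup_{\partial'\mathcal O}u+C_0\|f\|_{L^p(\mathcal O)} .
$$
{\rm(ii)} If $b,\sigma$ are bounded and Borel and $\sigma\sigma^*$ is uniformly elliptic, then \eqref{SDE} has a weak solution for every initial value.
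\end{corollary}

Let us place these results in the literature. For $a=a(t)$, maximal $L^p$-regularity for \eqref{L} is proved in \cite{CZ}. For rough $a(t,x)$, Abedin and Tralli \cite{AT} obtained a Harnack inequality under a Cordes--Landis or a continuity condition. The general kinetic problem ($n=2$) was posed in \cite{Si} and solved recently: Hao and Zhang \cite{HZ} proved \eqref{Kr} and the Harnack inequality, and a similar proof of the Aleksandrov estimate, found by the AI model Astra, is presented in \cite{L6}. In both works the exponent tends to infinity with $\kappa$, so they do not bound $p_*(2,d)$. Loher, Mooney and Mouhot \cite{LMM} obtained exponents independent of $\kappa$ when $a$ does not depend on $x_1$, and when $d=1$ and $a$ does not depend on $t$. For general $a$ they conjectured the threshold $4d$, the homogeneous dimension of phase space; on groups of Heisenberg type the homogeneous dimension is known to be a lower bound \cite{DGN}. We do not compute $p_*(2,d)$, but Theorem \ref{Main} gives the conjectured order up to a factor $\log d$. Theorem \ref{Low} shows that the analogous prediction for long chains is wrong by an unbounded factor.

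As in \cite{HZ,L6}, the oscillation of $a$ across scales will be controlled by the dissipation of a bounded quantity. Those papers smooth the law of $X$ in space. We instead average $t\mapsto a_t$ in time along each path. For a terminal time $T$ and a target $y$, we form the exponential martingale that would turn $X$ into a Gaussian bridge ending at $y$ if $a$ were equal to an average of its past. Integration in $y$, as in the method of mixtures \cite{PKL}, controls the law of $X$ in terms of a cost that depends only on the path of $a$. Related entropy bounds for martingales appear in \cite{EMZ}. The cost is a square function, and the concavity of $\det^{1/(2d)}$ shows that it is $O(Q\log Q)$ for most $T$. Some $T$ must be excluded, since the law at a given time can be singular \cite{FK}. A stopping time argument in the spirit of John--Nirenberg and of \cite{FS} then gives the $L^p$-estimate.

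Section 2 collects facts about polynomials, balls and matrix averages. Section 3 contains the estimate at a fixed terminal time. Theorem \ref{Main} and Corollary \ref{Cor} are proved in Section 4, and Theorem \ref{Low} in Section 5.

Below, $C$, $c$ and the constants implicit in $\lesssim$ are \emph{absolute}, while $C_M$ depends only on a parameter $M$. They may change from line to line. For a matrix $Y$, $\|Y\|$ is the operator norm and $|Y|$ the Hilbert--Schmidt norm. For a set, $|\cdot|$ is Lebesgue measure. We abbreviate
$$
\fp:=Q\log Q .
$$

\section{\bf Preliminaries}

\subsection{The covariance matrix}
Put
$$
\ve(\tau):=\Big(\tfrac{\tau^{n-1}}{(n-1)!},\dots,\tau,1\Big)^*,\quad
\Gamma_\tau:=\int_0^\tau\ve(u)\ve(u)^*\dif u,\quad
k_\tau(u,u'):=\ve(u)^*\Gamma_\tau^{-1}\ve(u').
$$
Then $\Gamma_\tau=D_\tau\Gamma_1D_\tau$, where $D_\tau:=\operatorname{diag}(\tau^{n-1/2},\dots,\tau^{3/2},\tau^{1/2})$.

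\begin{lemma}\label{Poly}
\begin{enumerate}[\rm(i)]
\item $n^{-Cn}\I\leq\Gamma_1\leq3\I$.
\item $|k_\tau|\leq n^2/\tau$ on $[0,\tau]^2$, $\partial_\tau k_\tau(u,u)=-k_\tau(\tau,u)^2$, and
$$
k_\tau(\tau,\tau)=\int_0^\tau k_\tau(\tau,u)^2\dif u=\frac{n^2}\tau,\qquad\int_0^\tau k_\tau(u,u)\dif u=n .
$$
\item For $0\leq u\leq\tau$ we have $|\frac{\dif}{\dif u}k_\tau(u,u)|\lesssim(n^2/\tau)^2$, and the partial derivatives of order $m\leq2$ of $(\tau,u)\mapsto k_\tau(\tau,u)^2$ are bounded by $C(n^2/\tau)^{2+m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $k_\tau$ is the reproducing kernel of the polynomials of degree less than $n$ in $L^2(0,\tau)$. Hence
$$
k_\tau(u,u')=\tau^{-1}\sum_{i<n}(2i+1)P_i(2u/\tau-1)P_i(2u'/\tau-1),
$$
where the Legendre polynomials satisfy $|P_i|\leq P_i(1)=1$ on $[-1,1]$. Together with $\partial_\tau\Gamma_\tau=\ve(\tau)\ve(\tau)^*$ this gives (ii). Markov's inequality states that $\|q'\|_\infty\leq2m^2\|q\|_\infty$ on $[0,1]$ for polynomials $q$ of degree $m$. Applying it to $k_1(u,u)$ and $k_1(1,u)^2$ and rescaling gives (iii). For (i), let $q=\xi\cdot\ve$, so that $\|q\|_2^2=\xi^*\Gamma_1\xi\leq3|\xi|^2$. The coordinates of $\xi$ are the derivatives of $q$ at $0$, so they are at most $(2n^2)^n\|q\|_\infty\leq(2n^2)^nn\|q\|_2$.
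\end{proof}

\subsection{Balls}
We use the balls of \cite{CZ}:
\begin{align*}
B_\rho&:=\{x:|x_j|\leq\rho^{2(n-j)+1},\ 1\leq j\leq n\},\\
\cQ_\rho(s,x)&:=\{(t,y):|t-s|\leq\rho^2,\ y-\e^{(t-s)A}x\in B_\rho\}.
\end{align*}
We have $|\cQ_\rho|=2|B_1|\rho^Q$ and $\e^{-C\fp}\leq|B_1|\leq6^n$. Also $B_\rho+B_{\rho'}\subset B_{\rho+\rho'}$, and $\e^{tA}B_\rho\subset B_{3\rho}$ for $|t|\leq\rho^2$. It follows, as in \cite[Lemma 2.3]{CZ}, that
\begin{equation}\label{eng}
\cQ_\rho(z)\cap\cQ_\rho(z')\neq\emptyset\quad\Longrightarrow\quad\cQ_\rho(z)\subset\cQ_{20\rho}(z').
\end{equation}
Vitali's covering argument therefore gives
\begin{equation}\label{max}
\big|\{z:|E\cap\cQ_\rho(z)|>\eta\rho^Q\text{ for some }\rho>0\}\big|\leq C^Q|E|/\eta .
\end{equation}
The components of $X_t-\e^{(t-s)A}X_s$ are iterated integrals of $V-V_s$. So for $s\leq t\leq s+\rho^2$,
\begin{equation}\label{stay}
\sup_{[s,t]}|V-V_s|\leq\rho\quad\Longrightarrow\quad X_t-\e^{(t-s)A}X_s\in B_\rho .
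\end{equation}

\subsection{A square function for positive matrices}
For symmetric $d\times d$ matrices $P\geq0$ and $R>0$, let $g:=\det(R^{-1}P)^{1/d}$ and
$$
\cD(P|R):=\tr(R^{-1}P)-d-d\log g,\qquad\cB(P|R):=\tr(R^{-1}P)+d-2d\sqrt g .
$$
Both are nonnegative, convex in $P$, and unchanged by $(P,R)\mapsto(SPS^*,SRS^*)$ for invertible $S$. Moreover $\cD(P|R)=\sum(\mu_i-1-\log\mu_i)$, where the $\mu_i$ are the eigenvalues of $R^{-1}P$.

\begin{lemma}\label{Mat}
\begin{enumerate}[\rm(i)]
\item $\cB\leq\cD$, and $\cD\leq C_M\cB$ if $g\geq1/M$. Furthermore
$$
\tr(R^{-1}P)\leq2\cB(P|R)+2d,\qquad\cD\big(\tfrac{P+R}2\big|R\big)\lesssim\cB(P|R).
$$
\item If $\frac14\I\leq R\leq4\I$ and $Y$ is symmetric with $\|Y\|\leq3$, then
$$
|\tr((P-R)Y)|\lesssim\cB(P|R)+|Y|^2 .
$$
\item If $\frac14\I\leq R\leq4\I$, then $\cB(P|\I)\lesssim\cB(P|R)+|R-\I|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) With $t:=\tr(R^{-1}P)\geq dg$ we have
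$$
\cD=(t-dg)+d(g-1-\log g),\qquad\cB=(t-dg)+d(\sqrt g-1)^2\geq(\sqrt t-\sqrt d)^2 .
$$
This proves the first three claims. The last follows from the second with $M=2$ and the convexity of $\cB$.

(ii) Conjugating by $R^{1/2}$ reduces the claim to $R=\I$ and $\|Y\|\leq12$. Diagonalize $P$. For $|y|\leq12$ and $\mu>0$ we have $|\mu-1||y|\lesssim\mu-1-\log\mu+y^2$. Apply this to the eigenvalues of $(P+\I)/2$ and the diagonal entries of $Y$, and use (i).

(iii) Let $g$ refer to the pair $(P,R)$. If $g<1/2$, then $\cB(P|R)\gtrsim d+\tr P\geq\cB(P|\I)$. Otherwise apply (i) and (ii) to the identity
$$
\cD(P|\I)=\cD(P|R)+\cD(R|\I)+\tr\big((P-R)(\I-R^{-1})\big).\qedhere
$$
\end{proof}

A \emph{profile} is a measurable map $a$ from $\R$ to the nonnegative symmetric matrices such that $\int_{-2}^2\tr a_t\,\dif t\leq d$ and $a=\I$ outside $[-2,2]$. Its backward averages
$$
a^\rho(t):=\frac1\rho\int_{-\infty}^t\e^{-(t-s)/\rho}a_s\dif s,\qquad\rho>0,
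$$
are positive definite and satisfy $\rho\,\dot a^\rho=a-a^\rho$.

\begin{lemma}\label{LP}
For each profile there is a function $G:(0,\infty)\to[-8d,0]$ such that for $h<\rho$,
$$
\int_\R(\det a^\rho)^{\frac1{2d}}\,\cB(a^h|a^\rho)\,\dif t\leq G(\rho)-G(h).
$$
\end{lemma}

\begin{proof}
The function $\Phi:=2d\det^{1/(2d)}$ is concave. Put $G(\rho):=\int_\R(\Phi(a^\rho)-2d)\dif t$. By Jensen's inequality $G\geq\int(\Phi(a)-2d)\geq-8d$. The tangent at $\I$ gives $G\leq\int\tr(a-\I)\leq0$. The integrand in the statement equals
$$
\Phi(a^\rho)-\Phi(a^h)+\Phi'(a^\rho)(a^h-a^\rho).
$$
Let $\tilde a:=(a^h)^\rho$ and $\eps:=h/\rho$. The resolvent identity reads $a^\rho=(1-\eps)\tilde a+\eps a^h$. By concavity on the segment from $\tilde a$ to $a^h$,
$$
\Phi'(a^\rho)(a^h-a^\rho)\leq(1-\eps)\Phi'(\tilde a)(a^h-\tilde a)=(1-\eps)\rho\,\tfrac{\dif}{\dif t}\Phi(\tilde a).
$$
The right side has integral zero, because $\tilde a(\pm\infty)=\I$.
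\end{proof}

\section{\bf Non-concentration at a fixed terminal time}

Call the process \eqref{X} \emph{normalized} if $b=0$, $X_0=0$, $a_t=0$ for $t>1$, and $\int_0^1\tr a_t\,\dif t\leq d$ almost surely. In this section $X$ is normalized, and we put $X=0$ and $a=0$ on $[-2,0)$. When forming the averages $a^\rho$ we also put $a=\I$ outside $[-2,2]$, so that each path of $a$ is a profile.

Fix $T\in[0,2]$ and $K\geq Q^2$. Let $\tau_j:=2K^{-j}$ for $j\geq-1$, and $s_j:=T-\tau_j$ for $j\geq0$. The process
$$
N_s:=\e^{(T-s)A}X_s\quad\text{satisfies}\quad\dif N_s=F_s\dif V_s,\quad F_s:=\ve(T-s)\otimes\I,\quad N_{s_0}=0 .
$$
For $j\geq0$ and $s\in[s_j,s_{j+1})$ define
$$
R_j:=a^{\tau_{j-1}}(s_j),\qquad U_s:=2\big(R_j+a^{\tau_{j+2}}(s)\big)^{-1},\qquad L_s:=\big(\Gamma_{T-s}^{-1}\ve(T-s)\big)\otimes U_s .
$$
The $nd\times d$ matrix $L$ is adapted, and on each $[s_0,s_J]$ it is bounded by a deterministic constant. Put
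\begin{align}
\Pi_s&:=\Gamma_2^{-1}\otimes\I+\int_{s_0}^sL_ra_rL_r^*\dif r,\nonumber\\
\cC_s&:=\int_{s_0}^s\tr\big[a(F^*\Pi F-2L^*F)\big]\dif r+\log\frac{\det\Pi_s}{\det\Pi_{s_0}} .\label{cost}
\end{align}
Since $\dot\cC=\tr[a(L-\Pi F)^*\Pi^{-1}(L-\Pi F)]$, the process $\cC$ is nonnegative and nondecreasing. Let $\gamma_\Pi$ denote the centered Gaussian measure with covariance $\Pi^{-1}$, and also its density. The \emph{cost} of level $J\geq1$ is
$$
\cK_J(T):=\cC_{s_J}-2\log\gamma_{\Pi_{s_J}}(B_{\sqrt{\tau_J}}).
$$
For given $K$, it depends only on $T$, $J$ and the profile $a$.

\begin{lemma}\label{Bridge}
Let $\Lambda\geq\vartheta\geq1$, and let $O\subset\R^{nd}$ be a Borel set with $\gamma_{\Pi_{s_0}}(O)\leq\e^{-\Lambda}$. Then
$$
\bP\big(\exists J\geq1:\ \cK_J(T)\leq\vartheta\ \text{ and }\ N_{s_J}+B_{\sqrt{\tau_J}}\subset O\big)\leq3\vartheta/\Lambda .
$$
\end{lemma}

\begin{proof}
Define $\ell_s:=\int_{s_0}^s(L-\Pi F)\dif V$ and $m_s:=\int_{s_0}^s\ell^*F\dif V$. These are square integrable martingales on each $[s_0,s_J]$. For $y\in\R^{nd}$ let $z_s:=y-N_s$ and
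$$
\mathcal E^y_s:=\gamma_{\Pi_s}(z_s)\exp\big(\ell_s\cdot z_s+m_s-\tfrac12\cC_s\big).
$$
It\^o's formula gives
\begin{align*}
\dif\big(-\tfrac12z^*\Pi z\big)&=z^*\Pi F\dif V-\tfrac12\tr(aF^*\Pi F)\dif s-\tfrac12z^*LaL^*z\,\dif s,\\
\dif(\ell\cdot z+m)&=z^*(L-\Pi F)\dif V-\tr\big(aF^*(L-\Pi F)\big)\dif s .
\end{align*}
By \eqref{cost}, $\dif\log\mathcal E^y=z^*L\dif V-\frac12z^*LaL^*z\,\dif s$. So $\mathcal E^y$ is a positive local martingale, and
$$
Z_s:=\int\mathcal E^y_s\big(1+\e^\Lambda\1_O(y)\big)\dif y
$$
has mean at most $2$ at every stopping time with values in some $[s_0,s_J]$.

The measure $\gamma_\Pi$ and the sets $B_\rho$ are symmetric. Since $\cosh\geq1$, dropping the factor $\e^{\ell\cdot z}$ can only decrease an integral over $B_\rho$ or $\R^{nd}$. Hence $\log Z_s\geq m_s-\cC_s/2$. Call $J$ successful if it has the two properties in the statement. In that case $\cC_{s_J}\leq\vartheta$ and
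$$
\log Z_{s_J}\geq m_{s_J}+\Lambda-\vartheta/2 .
$$
Fix $J_0$, and let $\varsigma$ be the minimum of $s_{J_0}$, of $\inf\{s:\cC_s>\vartheta\}$, and of the first successful $s_J$. By Jensen's inequality,
$$
\log2\geq\E\log Z_\varsigma\geq-\vartheta/2+\Lambda\,\bP(\text{some }J\leq J_0\text{ is successful}).
$$
Now let $J_0\to\infty$.
\end{proof}

The next result is the core of the proof of Theorem \ref{Main}. It is deterministic, and its bound does not depend on $J$.

\begin{proposition}\label{Cost}
For each $M\geq2$ one can choose $K=C_MQ^2$ so that the following holds for every profile. For all $T\in[0,2]$ outside a set of measure at most $1/M$, we have $\cK_J(T)\leq C_M\fp$ for every $J\geq1$ such that
\begin{equation}\label{H}
\tr a^{\tau_{j-1}}(T)\leq Md,\qquad\det a^{\tau_{j-1}}(T)\geq M^{-d},\qquad0\leq j<J .
\end{equation}
\end{proposition}

\begin{proof}
For $j\geq0$ put
$$
\beta_j:=\cB(a^{\tau_j}|a^{\tau_{j-1}})+\cB(a^{\tau_{j+2}}|a^{\tau_{j-1}}),\qquad\hat\beta_j:=(\det a^{\tau_{j-1}})^{\frac1{2d}}\beta_j .
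$$
Lemma \ref{LP} and telescoping give $\sum_j\int_\R\hat\beta_j\dif t\leq32d$.

We write $O_j(m)$ for a quantity bounded in absolute value by $\int\beta_j(T-u)\pi(\dif u)$, where $\pi$ is a measure on $[0,\tau_j]$ of mass at most $Cm$ that \emph{depends only on $n$, $K$ and $j$}. For each $j$, Steps 4 and 5 below produce a bounded number of such measures. Normalize them to have mass one, and let $\pi_j$ be their sum plus the Dirac mass at $0$. Then
$$
S(T):=\sum_j\int\hat\beta_j(T-u)\pi_j(\dif u)\quad\text{satisfies}\quad\int_0^2S(T)\dif T\lesssim d .
$$
So $S(T)\leq CMd$ outside a set of measure at most $1/M$. Fix such a $T$, and fix $J$ satisfying \eqref{H}. When working at a level $j<J$ we write $\rho=\tau_{j-1}$ and $h=\tau_{j+2}$.

\medskip\noindent
\emph{Step 1: $a^\rho$ is comparable to $R_j$ on $[s_j,T]$.}
We have $\beta_j(T)\leq\sqrt M\,S(T)\leq C_Md$. By Lemma \ref{Mat}(i), $a^{\tau_j}(T)\leq C_Md\,a^\rho(T)$. If $K/Q^2$ is large enough in terms of $M$, then
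$$
a^\rho(T)\leq R_j+\frac1\rho\int_{s_j}^Ta_t\dif t\leq R_j+\frac\e K\,a^{\tau_j}(T)\leq R_j+\frac12a^\rho(T).
$$
Since $\e^{t/\rho}a^\rho(t)$ is nondecreasing, it follows that
\begin{equation}\label{comp}
\tfrac12R_j\leq a^\rho(t)\leq4R_j,\qquad t\in[s_j,T].
\end{equation}
Together with \eqref{H} this yields
\begin{equation}\label{Rj}
\tr R_j\leq2Md,\qquad\det R_j\geq(4M)^{-d},
\end{equation}
and $\beta_j\leq C_M\hat\beta_j$ on $[s_j,T]$. Consequently
\begin{equation}\label{sum}
\sum_{j<J}|O_j(m)|\leq C_M\,md .
\end{equation}

\noindent
\emph{Step 2: change of reference.} We claim that for $t\in[s_j,T]$,
\begin{equation}\label{ref}
\cB(a^h(t)|R_j)+\cB(a^{\tau_j}(t)|R_j)\lesssim\beta_j(t)+\beta_j(s_j)+\frac1{\tau_j}\int_{s_j}^T\beta_j\dif r=:\beta_j^*(t).
\end{equation}
We \emph{normalize at level $j$}: we replace $a$ by $R_j^{-1/2}aR_j^{-1/2}$ and $U$ by $R_j^{1/2}UR_j^{1/2}$, so that $R_j=\I$. Let $Y:=a^\rho(t)-\I$ and $\Psi:=a^h-a^\rho$. From $\Psi=(\rho-h)\dot a^\rho-h\dot\Psi$ we get
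$$
(\rho-h)Y=\int_{s_j}^t\Psi\,\dif r+h\big(\Psi(t)-\Psi(s_j)\big).
$$
Multiply by $Y$ and take the trace. By \eqref{comp} and Lemma \ref{Mat}(ii), $|Y|^2\leq CK^{-1}(\beta_j^*(t)+|Y|^2)$. For large $K$ this gives $|Y|^2\leq\beta_j^*(t)$, and \eqref{ref} follows from Lemma \ref{Mat}(iii).

\medskip\noindent
\emph{Step 3: decomposition of the cost.} Put
$$
\varkappa(s,t):=k_{T-s}(T-s,T-t)^2,\qquad\nu(s):=\frac{n^2}{T-s}=\int_s^T\varkappa(s,t)\dif t,\qquad H_s:=U_sa_sU_s .
$$
By the definitions, $L_s^*F_s=\nu(s)U_s$ and
$$
F_t^*\Pi_tF_t=k_2(T-t,T-t)\,\I+\int_{s_0}^t\varkappa(s,t)H_s\dif s .
$$
We insert these in \eqref{cost} and extend the $t$-integration up to $T$, which is allowed because $\tr(a_tH_s)\geq0$. The term $\log\det\Pi_{s_J}$ cancels in $\cK_J$. Using Lemma \ref{Poly}, we find $\cK_J(T)\leq CQ+\cI+\cV$, where
\begin{align*}
\cI&:=\int_{s_0}^{s_J}\Big\{\int_s^T\varkappa(s,t)\tr(a_tH_s)\dif t-2\nu\tr(a_sU_s)+\nu d\Big\}\dif s,\\
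\cV&:=n^2d\log\tau_J-2\log\int_{B_{\sqrt{\tau_J}}}\e^{-z^*\Pi_{s_J}z/2}\dif z .
\end{align*}
Introduce the forward average
$$
\check a(s):=\frac1n\int_s^Tk_{T-s}(T-t,T-t)\,a_t\dif t .
$$
By Lemma \ref{Poly}(ii), $n\check a'(s)=\int_s^T\varkappa(s,t)a_t\dif t-\nu a_s$. On $[s_j,s_{j+1})$, normalized at level $j$, the integrand of $\cI$ therefore equals
$$
\int_s^T\varkappa(s,t)\tr\big[(a_t-\I)(H_s-\I)\big]\dif t+\nu\tr\big[a_s(U_s-\I)^2\big]+n\tr\check a'(s).
$$
Let $\cI_j$ be the integral of the first two terms over $[s_j,s_{j+1})$. In the original coordinates,
\begin{equation}\label{dec}
\cI=\sum_{j<J}\cI_j+n\Sigma,\qquad\Sigma:=\sum_{j<J}\tr\big[R_j^{-1}\big(\check a(s_{j+1})-\check a(s_j)\big)\big].
\end{equation}

\noindent
\emph{Step 4: $\cI_j=O_j(n^2\log K)$.}
Normalize at level $j$. Let $\lambda:=(a^h-\I)/2\geq-\I/2$ and $w:=U-\I=(\I+\lambda)^{-1}-\I$, so that $\|w\|\leq1$. Then
\begin{equation}\label{aH}
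a-\I=2\lambda+2h\dot\lambda,\qquad H-\I=-w^2-2h\dot w .
\end{equation}
Moreover $\tr(\lambda\dot w)=\frac\dif{\dif s}\tr\chi_1(\lambda)$ and $\tr(\dot\lambda w^2)=\frac\dif{\dif s}\tr\chi_2(\lambda)$, where
$$
\chi_1(x):=-\int_0^x\frac{y\,\dif y}{(1+y)^2},\qquad\chi_2(x):=\int_0^x\frac{y^2\dif y}{(1+y)^2}.
$$
For $x\geq-1/2$, each of $|\chi_1|$, $|\chi_2|$ and $x^2/(1+x)^2$ is at most $C(x-\log(1+x))$. So Lemma \ref{Mat}(i), (ii) and \eqref{ref} give, for $s\in[s_j,s_{j+1}]$ and $t\in[s_j,T]$,
\begin{equation}\label{quad}
|w_s|^2+\sum_{i=1,2}\Big(|\tr\chi_i(\lambda_s)|+|\tr(\lambda_tw_s^i)|\Big)\lesssim\beta_j^*(s)+\beta_j^*(t).
\end{equation}
Integration by parts in $t$ gives $\int_s^T\varkappa(s,t)(a_t-\I)\dif t=\Xi(s)-2h\nu^2\lambda_s$, where
$$
\Xi(s):=2\int_s^T(\varkappa-h\partial_t\varkappa)(s,t)\lambda_t\dif t+2h\varkappa(s,T)\lambda_T .
$$
Hence
\begin{align*}
\cI_j=\int_{s_j}^{s_{j+1}}\Big\{&\tr\big[\big(\nu\I+2\nu\lambda+2h\nu^2\lambda-\Xi\big)w^2\big]-2h\tr(\Xi\dot w)\\
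&+4h^2\nu^2\tfrac\dif{\dif s}\tr\chi_1(\lambda)+2h\nu\tfrac\dif{\dif s}\tr\chi_2(\lambda)\Big\}\dif s .
\end{align*}
On this interval $hn^2\nu\leq n^4/K\leq1$. By Lemma \ref{Poly}(iii), both $\Xi(s)$ and $h\dot\Xi(s)$ are therefore integrals of $\lambda_{T-u}$ against signed measures in $u$ of total variation at most $C\nu(s)$. These measures depend only on $n$, $h$ and $T-s$. Now integrate the last three terms by parts in $s$. What remains is an integral of the quantities in \eqref{quad} against a measure of total variation at most $C+C\int_{s_j}^{s_{j+1}}\nu\,\dif s\lesssim n^2\log K$. This proves the claim. By \eqref{sum},
$$
\sum_{j<J}\cI_j\leq C_Mn^2d\log K\leq C_M\fp .
$$

\noindent
\emph{Step 5: $\Sigma\leq C_Md$.}
Summation by parts gives
$$
\Sigma\leq\tr\big[R_{J-1}^{-1}\check a(s_J)\big]+\sum_{j=0}^{J-2}\tr\big[(R_j^{-1}-R_{j+1}^{-1})\check a(s_{j+1})\big].
$$
Normalize at level $j$. By \eqref{aH}, Lemma \ref{Poly} and an integration by parts, $\check a(s_{j+1})-\I$ is an integral of $\lambda$ against a signed measure of total variation at most $C$. By Lemma \ref{Mat}(ii) and \eqref{ref},
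$$
\tr\big[Y\check a(s_{j+1})\big]\leq\tr Y+C|Y|^2+O_j(1)\qquad\text{for symmetric $Y$ with }\|Y\|\leq1 .
$$
Taking $j=J-1$ and $Y=\I$ bounds the first term by $C_Md$.

For $j\leq J-2$ take $Y=\max(\I-R_{j+1}^{-1},-\I)$, defined by functional calculus. Then $Y\geq\I-R_{j+1}^{-1}$, $|Y|^2\lesssim\cD(R_{j+1}|\I)$, and
$$
\tr Y\leq\tr(R_{j+1}-\I)=\log\det R_{j+1}+\cD(R_{j+1}|\I).
$$
In the original coordinates, the $j$th summand is thus at most
$$
\log\det R_{j+1}-\log\det R_j+C\,\cD(R_{j+1}|R_j)+O_j(1).
$$
By \eqref{Rj} and Lemma \ref{Mat}(i), $\cD(R_{j+1}|R_j)\leq C_M\cB(R_{j+1}|R_j)$. Since $R_{j+1}=a^{\tau_j}(s_{j+1})$, \eqref{ref} gives $\cB(R_{j+1}|R_j)=O_j(1)$. The logarithms telescope, and the claim follows from \eqref{Rj} and \eqref{sum}.

\medskip\noindent
\emph{Step 6: $\cV\leq C_M\fp$.}
By \eqref{aH}, $\int_{s_j}^{s_{j+1}}H_s\dif s\leq2\tau_jR_j^{-1}$. On the same interval, Lemma \ref{Poly} gives
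$$
L_sa_sL_s^*\leq\nu\,\Gamma_{T-s}^{-1}\otimes H_s\leq n^{Cn}\tau_{j+1}^{-1}K^{j+1-J}D_{\tau_J}^{-2}\otimes H_s .
$$
Therefore
$$
\Pi_{s_J}\leq K^2n^{Cn}D_{\tau_J}^{-2}\otimes\Big(\I+\sum_{j<J}K^{j-J}R_j^{-1}\Big).
$$
Put $R:=R_{J-1}$. Since $\rho\,a^\rho(T)$ increases with $\rho$, \eqref{comp} shows that each term of the sum is at most $CR^{-1}$. By \eqref{Rj} we also have $R_j^{-1}\leq\e^{C_Md}\I$, so the terms with $J-j>C_Md$ add up to at most $\I\leq2MdR^{-1}$. Hence
$$
\Pi_{s_J}\leq n^{-1}\delta^{-2}D_{\tau_J}^{-2}\otimes R^{-1}\quad\text{and}\quad\delta^2R\leq\I,\qquad\text{with }\delta=Q^{-C_Mn}.
$$
The set $(D_{\tau_J}\otimes\delta R^{1/2})B_1$ is then contained in $B_{\sqrt{\tau_J}}$, and $z^*\Pi_{s_J}z\leq1$ on it. Its measure is
$$
\tau_J^{n^2d/2}\delta^{nd}(\det R)^{n/2}|B_1|\geq\tau_J^{n^2d/2}\e^{-C_M\fp}.
$$
This proves the claim. Steps 3--6 give $\cK_J(T)\leq C_M\fp$.
\end{proof}

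\section{\bf Proof of Theorem \ref{Main}}

\subsection{Restarting the process}
For $\eta>0$ let
$$
\omega(\eta):=\sup\,\E\int_0^1(\det a_t)^{\frac1{4d}}\1_E(t,X_t)\dif t\leq1,
$$
where the supremum is over all normalized $X$ and all Borel sets $E\subset\R^{1+nd}$ with $|E|\leq\eta$. Given $p\geq4\fp$, put $\Omega(\eta):=\sup_{\lambda\geq1}\lambda^{-1/p}\omega(\lambda\eta)$. Thus $\omega(\lambda\eta)\leq(1+\lambda^{1/p})\Omega(\eta)$ for all $\lambda>0$.

We may work on the canonical path space, so regular conditional probabilities are available. Let $b=0$ and let $\varsigma\leq\varsigma'$ be bounded stopping times. Suppose that a number $\delta>0$, a matrix $R>0$ and a Borel set $E$ are determined by $\cF_\varsigma$, that $\varsigma'-\varsigma\leq\delta$, and that $\int_\varsigma^{\varsigma'}\tr(R^{-1}a_t)\dif t\leq\delta d$. Conditionally on $\cF_\varsigma$, the martingale $(\delta R)^{-1/2}(V_{(\varsigma+\delta u)\wedge\varsigma'}-V_\varsigma)$ drives a normalized process $X'$. Up to time $\varsigma'$ we have $X_{\varsigma+\delta u}=\e^{\delta uA}X_\varsigma+(D_\delta\otimes R^{1/2})X'_u$. Hence
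\begin{equation}\label{inv}
\E\Big[\int_\varsigma^{\varsigma'}(\det a_t)^{\frac1{4d}}\1_E(t,X_t)\dif t\,\Big|\,\cF_\varsigma\Big]\leq\delta(\det R)^{\frac1{4d}}\,\omega\big(\delta^{-\frac Q2}(\det R)^{-\frac n2}|E|\big).
\end{equation}

The next lemma replaces $R$, which must be known in advance, by the realized average of $a$. Restarting when a determinant doubles is a device from the theory of linear bandits \cite{APS}. We write $a_I$ for the mean of $a$ over an interval $I$.

\begin{lemma}\label{Restart}
Let $X$ be normalized, $\varsigma$ a bounded stopping time, and $r\in(0,1]$ an $\cF_\varsigma$-measurable number. Suppose that $|E\cap\cQ_\rho(\varsigma,X_\varsigma)|\leq\eta\rho^Q$ for all $\rho\geq\sqrt r$. Put
$$
I:=[\varsigma,\varsigma+r),\qquad\Delta:=(\det a_I)^{1/d},\qquad\xi:=(rd)^{-1/2}\sup_I|V-V_\varsigma| .
$$
Then
$$
\E\Big[\int_I(\det a_t)^{\frac1{4d}}\1_E(t,X_t)\dif t\,\Big|\,\cF_\varsigma\Big]\lesssim\Omega(\eta)\,\E\big[r(\Delta^{\frac14}+\Delta^{\frac18})(1+\xi)^{\frac12}\,\big|\,\cF_\varsigma\big].
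$$
\end{lemma}

\begin{proof}
After conditioning, translating and dilating, we may assume that $\varsigma=0$, $r=1$, $X_0=0$ and $V_0=0$. The bracket of $V$ remains bounded. For $\eps>0$ let $\Lambda_t:=\eps\I+\int_0^ta_s\dif s$ and $\xi_t:=d^{-1/2}\sup_{[0,t]}|V|$. Put $\theta_0:=0$. Let $\theta_{i+1}$ be the first $t>\theta_i$ at which
$$
t=1\wedge(\theta_i+1/d),\quad\text{or}\quad1+\xi_t=2(1+\xi_{\theta_i}),\quad\text{or}\quad\tr\big(\Lambda_{\theta_i}^{-1}(\Lambda_t-\Lambda_{\theta_i})\big)=1 .
$$
By \eqref{stay}, on $[\theta_i,\theta_{i+1}]$ the point $(t,X_t)$ stays in $\cQ_\rho(0,0)$ with $\rho=2\sqrt d(1+\xi_{\theta_i})$. Apply \eqref{inv} to $E\cap\cQ_\rho(0,0)$ with $\delta=1/d$ and $R=\Lambda_{\theta_i}$. Since $p\geq4\fp$, we have $(2d)^{Q/p}\leq\e$, $Q/p\leq1/4$ and $nd/(2p)\leq1/8$. So the conditional contribution of this piece is at most
$$
Cd^{-1}\Omega(\eta)\big(\Delta_i^{1/4}+\Delta_i^{1/8}\big)(1+\xi_{\theta_i})^{1/4},\qquad\Delta_i:=(\det\Lambda_{\theta_i})^{1/d}.
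$$
At most $d+1+\log_2(1+\xi)$ pieces end by the first two rules. On a piece that ends by the third rule, $\det\Lambda$ at least doubles. For $\alpha=\frac14,\frac18$, the sum of $\Delta_i^\alpha$ over these last pieces is therefore at most $Cd(\det\Lambda_1)^{\alpha/d}$. Sum over all pieces and let $\eps\to0$.
\end{proof}

\subsection{Case: normalized processes}

\begin{proposition}\label{Step}
There is an absolute constant $C_1\geq2$ such that $\omega(\e^{-C_1\fp}\eta)\leq\frac12\Omega(\eta)$ for all $p\geq4\fp$ and $0<\eta<|\cQ_1|$.
\end{proposition}

\begin{proof}
Let $X$ be normalized. By regularity of measures, it is enough to bound
$$
\mathcal J:=\E\int_0^1(\det a_t)^{\frac1{4d}}\1_{E_0}(t,X_t)\dif t
$$
for a compact subset $E_0$ of an open set $E$ with $|E|\leq2\e^{-C_1\fp}\eta$. For $z\in E_0$ let
$$
\varrho(z):=\sup\{\rho:|E\cap\cQ_\rho(z)|>\eta\rho^Q\}.
$$
This function is positive and lower semicontinuous, so it is bounded away from zero on $E_0$. We have $|E\cap\cQ_{\varrho(z)}(z)|=\eta\varrho(z)^Q$, and hence $\varrho\leq1/2$ if $C_1$ is large.

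Let $\varsigma_1$ be the first $t\geq0$ with $(t,X_t)\in E_0$. Put $z_i:=(\varsigma_i,X_{\varsigma_i})$ and $r_i:=\varrho(z_i)^2$, and let $\varsigma_{i+1}$ be the first $t\geq\varsigma_i+r_i$ with $(t,X_t)\in E_0$. We keep the finitely many $i$ with $\varsigma_i\leq1$. The intervals $I_i:=[\varsigma_i,\varsigma_i+r_i)\subset[0,2]$ are disjoint and contain all visits to $E_0$ during $[0,1]$.

Let $\Delta_i,\xi_i$ be the quantities of Lemma \ref{Restart} for $I_i$. Then $\sum r_i\Delta_i\leq1$, and $\E\sum r_i\xi_i^2\leq4$ by Doob's inequality. Also $\Delta^{1/4}+\Delta^{1/8}\leq2(1\wedge\Delta)^{1/8}(1+\Delta)^{1/4}$. Lemma \ref{Restart} and H\"older's inequality give
\begin{equation}\label{J}
\mathcal J\lesssim\Omega(\eta)\Big(\E\sum_ir_i(1\wedge\Delta_i)\Big)^{1/8}.
\end{equation}
Let $M\geq2$. We show that the expectation in \eqref{J} is at most $C/M$ if $C_1$ is large in terms of $M$. Choosing first $M$ and then $C_1$ will finish the proof.

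We need a covering fact. Suppose that some of the $I_i$ are each contained in a given closed interval. Choose a minimal subfamily of these closed intervals such that each of those $I_i$ still lies in one member. Then \emph{no point belongs to more than three members}. Indeed, the members are not nested, and each contains an $I_i$ that lies in no other member. If three members share a point, the $I_i$ attached to the middle one must contain that point, and the $I_i$ are disjoint.

Call $i$ \emph{bad} if one of the following holds:
\begin{enumerate}[(a)]
\item $\tr a_I>Md$ for some closed interval $I$ with $I_i\subset I\subset[-2,2]$;
\item $\det a_I<M^{-d}$ for some such $I$;
\item (a) fails, and $|V_t-V_{\varsigma_i}|>M\sqrt{dr_i}$ for some $t\in[\varsigma_i,\varsigma_i+2r_i]$.
\end{enumerate}
The covering fact gives $\sum_{\rm(a)}r_i\leq3/M$. Since $\det^{1/d}$ is superadditive, it also gives $\sum_{\rm(b)}r_i\Delta_i\leq12/M$. For (c), stop $V-V_{\varsigma_i}$ when the trace of its bracket reaches $2Mdr_i$. Doob's inequality shows that (c) has conditional probability at most $2/M$ given $\cF_{\varsigma_i}$. So $\E\sum_{\rm(c)}r_i\leq4/M$.

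Let $\mathcal T$ be the union of the intervals $[\varsigma_i+r_i,\varsigma_i+2r_i]\subset[0,2]$ over the remaining, \emph{good}, indices. The covering fact, applied to the intervals $[\varsigma_i,\varsigma_i+2r_i]$, gives $\sum_{\rm good}r_i\leq6|\mathcal T|$. It remains to prove that $\E|\mathcal T|\leq3/M$.

Take $K$ from Proposition \ref{Cost} with $3M$ in place of $M$. Let $T\in[\varsigma_i+r_i,\varsigma_i+2r_i]$ with $i$ good, and choose $J\geq1$ with $\tau_J\leq r_i<\tau_{J-1}$. For $j<J$ we have $\rho:=\tau_{j-1}\geq2r_i$, so $I_i\subset[T-\rho,T]$. Moreover
$$
\e^{-1}a_{[T-\rho,T]}\leq a^\rho(T)\leq\sum_{k\geq1}k\e^{1-k}a_{[T-k\rho,T]},\qquad a^{\tau_{-1}}(T)\geq\e^{-1}\I .
$$
Since (a) and (b) fail, \eqref{H} holds with $3M$.

Next, $s_J\in[\varsigma_i,T]$. Put $\rho_i:=M\sqrt{dr_i}$. Since (c) fails, \eqref{stay} shows that $(T,y)\in\cQ_{4\rho_i}(z_i)$ for every $y\in N_{s_J}+B_{\sqrt{\tau_J}}$. By \eqref{eng}, $\cQ_{80\rho_i}(T,y)\supset\cQ_{\sqrt{r_i}}(z_i)$. So $(T,y)$ belongs to the deterministic open set
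$$
E':=\big\{z:|E\cap\cQ_\rho(z)|>(100M\sqrt d)^{-Q}\eta\rho^Q\text{ for some }\rho>0\big\}.
$$
In other words $N_{s_J}+B_{\sqrt{\tau_J}}\subset E'_T$, the section of $E'$ at time $T$.

By \eqref{max}, $|E'|\leq\e^{(C_M-C_1)\fp}$. By Lemma \ref{Poly}(i), the density $\gamma_{\Pi_{s_0}}$ is at most $\e^{C\fp}$. Hence, for $C_1$ large, $\gamma_{\Pi_{s_0}}(E'_T)\leq\e^{-C_1\fp/2}$ for all $T$ outside a deterministic set of measure at most $1/M$. By Proposition \ref{Cost}, $\cK_J(T)\leq C_M\fp$ for all $T\in\mathcal T$ outside a random set of measure at most $1/M$. Lemma \ref{Bridge} and Fubini's theorem now give
$$
\E|\mathcal T|\leq2/M+C_M/C_1\leq3/M
$$
for $C_1$ large.
\end{proof}

Take $p=p_0:=2C_1\fp$ and put $g(\eta):=\eta^{-1/p_0}\omega(\eta)$. Since $\sqrt\e<2$, Proposition \ref{Step} gives
$$
g(\e^{-C_1\fp}\eta)\leq\sup_{\eta'\geq\eta}g(\eta'),\qquad0<\eta<|\cQ_1| .
$$
For $\eta\geq\e^{-C_1\fp}|\cQ_1|$ we have $g(\eta)\leq C$, because $\omega\leq1$ and $|\cQ_1|\geq\e^{-C\fp}$. By induction $g\leq C$ everywhere. If $p\geq2p_0$ and $\|f\|_p=1$, then $|\{f>\lambda\}|\leq\lambda^{-p}$. So for normalized $X$,
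\begin{equation}\label{norm}
\E\int_0^1(\det a_t)^{\frac1{4d}}f(t,X_t)\dif t\leq1+C\int_1^\infty\lambda^{-2}\dif\lambda\leq C\|f\|_p .
\end{equation}

\subsection{Case: general It\^o processes}
Multiplying $X$ by a constant reduces \eqref{main} to the case $\mathbb A+\mathbb B^2=d$. Restart the process whenever $\int\tr a_t\dif t$ has grown by $d$ or $\int|b_t|\dif t$ has grown by $\sqrt d$. The expected number of pieces is at most $3$. Thus we may assume that $X_0=0$, $\int_0^1\tr a_t\dif t\leq d$ and $\int_0^1|b_t|\dif t\leq\sqrt d$. The same restarting extends \eqref{norm} to all processes with $b=0$ and $\mathbb A\leq2d$.

We now imitate the drift by a martingale. Fix $k\geq2$ and put $u_j:=\int_{(j-1)/k}^{j/k}b_t\dif t$ for $1\leq j<k$. Take an independent Brownian motion. By thresholding its increment over $[j/k,(j+1)/k]$, construct $\zeta_j$ with values in $\{|u_j|,-\sqrt d\}$ and with conditional mean zero given the original process. Then $\zeta_j(t):=\E[\zeta_j|\cF_t]$, in the enlarged filtration, is a continuous martingale that moves only during that interval. Let $X^k$ be driven by
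$$
V^k_t:=V_t-\int_0^tb_s\dif s+\sum_{j:\,u_j\neq0}\zeta_j(t)\frac{u_j}{|u_j|}.
$$
Its diffusion matrix satisfies $a^k\geq a$ and $\E\int_0^1\tr a^k_t\dif t\leq d+\sqrt d\,\E\sum|u_j|\leq2d$.

Let $\mathcal A_k$ be the event that $\zeta_j=|u_j|$ for all $j$. Given the original process, it has probability $\prod(1+|u_j|/\sqrt d)^{-1}\geq1/\e$. Since $\E|\zeta_j(t)|\leq2\E|u_j|$, we have $\E\,\1_{\mathcal A_k}\int_0^1|V^k_t-V_t|\dif t\leq4\sqrt d/k$. So for $0\leq f\in C_c^\infty$,
$$
\E\int_0^1(\det a_t)^{\frac1{4d}}f(t,X_t)\dif t\leq\e\liminf_{k\to\infty}\E\int_0^1(\det a^k_t)^{\frac1{4d}}f(t,X^k_t)\dif t\leq C\|f\|_p .
$$
The weighted occupation measure therefore has a density of norm at most $C$ in $L^{p/(p-1)}$, and the bound extends to Borel $f$. Theorem \ref{Main} is proved.

\begin{proof}[Proof of Corollary \ref{Cor}]
(i) Write $\sL^\alpha$ for \eqref{L} with coefficient $\alpha$. On $\overline{\mathcal O}$ put
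$$
g:=\inf_{\alpha>0}\,(\det\alpha)^{-1/(4d)}(\partial_tu+\sL^\alpha u)^-,
$$
where $\alpha$ runs over constant matrices. This function is bounded and upper semicontinuous, and $g\leq f$ a.e. Choose a continuous $\tilde g>g$ with $\|\tilde g\|_{L^p(\mathcal O)}\leq\|f\|_{L^p(\mathcal O)}+\eps$. Near each point, some constant $\alpha>0$ satisfies
$$
\partial_tu+\sL^\alpha u+(\det\alpha)^{1/(4d)}\tilde g\geq0 .
$$
The left side is concave in $\alpha$. So a partition of unity gives a smooth uniformly elliptic $\alpha(t,x)$ that satisfies the inequality on all of $\overline{\mathcal O}$. Start the corresponding diffusion at a point of $\mathcal O$, and switch off the noise when it leaves. It leaves through $\partial'\mathcal O$, and $\mathbb A\leq1$ because $|x_n|\leq1$ in $\mathcal O$. Now apply It\^o's formula and \eqref{main}, and let $\eps\to0$.

(ii) This is Krylov's compactness argument \cite[Section 2.6]{Kr}. Mollify $b$ and $\sigma\sigma^*$. The resulting solutions are tight. By Theorem \ref{Main} they satisfy \eqref{Kr} uniformly on each unit time interval, and hence so does any limit point. In the martingale problem one may therefore replace the coefficients by fixed continuous ones, with an error controlled by their distance in $L^p_{loc}$, and pass to the limit.
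\end{proof}

\section{\bf Proof of Theorem \ref{Low}}

Let $L:=\lfloor\log_2n\rfloor$. Let $M$ be a large absolute constant, fixed in Lemma \ref{Bias}, and let $j_0$ be the least integer with $4^{j_0}\geq16M$. Testing \eqref{Kr} with $a=\I$, $X_0=0$ and $f=\1_{\cQ_\rho(0,0)}$, and letting $\rho\to0$, shows that $p\geq Q/2$ is necessary. This settles the case $L<2j_0$, so we assume $L\geq2j_0$.

The idea is that a short period of feedback can bias one Fourier mode of $X$, and that a polynomial of degree less than $n$ can shield this mode from the noise for a long time. At the cost of a fixed proportion of the terminal times, we bias about $n^2d$ modes on each of about $\log n$ scales, and then we iterate.

\subsection{A deterministic profile}
For $1\leq k\leq4^L$ let $v(k)$ be the largest $i$ such that $4^i$ divides $k$. Put $\alpha_k:=8^{v(k)}/Z$, where $Z$ is chosen so that the $\alpha_k$ have mean one. Then $Z=2^L+\frac34(2^L-1)$, and $2^{-L-1}\leq\alpha_k\leq4^L$.

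To \emph{subdivide} an interval, cut it into $2\cdot4^L$ equal \emph{periods}, and cut each period into $2\cdot4^L$ equal \emph{cells}, numbered from the left. On the cell with number $k\leq4^L$ set $\bar a:=\alpha_k$. The other cells are called \emph{free}. Subdivide $[0,1]$, then subdivide every free cell, and continue for $G$ generations. On the free cells of the last generation set $\bar a:=1$. The function $\bar a$ has mean one on every free cell and on each half of every period.

Let $\mathcal T$ be the set of those $T$ that, in each generation, lie in a free cell in the right half of the interval being subdivided. Then $|\mathcal T|=4^{-G}$.

Let $j_0\leq j<L$. A cell with number $k\leq4^L$ is \emph{marked at level $j$} if $v(k)=j$ and, for every $j<i\leq L$, the distance $t_i$ from $k$ to the next multiple of $4^i$ satisfies
\begin{equation}\label{mark}
t_i\geq3^{i-j}4^j/12 .
\end{equation}
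Three quarters of the multiples of $4^j$ have $v(k)=j$. The proportion that is lost through \eqref{mark} is at most $\frac1{12}\sum_{i>j}(3/4)^{i-j}\leq\frac14$. So each period contains at least $4^{L-j}/2$ cells marked at level $j$.

\begin{lemma}\label{Shield}
Let $\mathsf c$ be a cell marked at level $j$. Choose the origin and unit of time so that $\mathsf c=[0,1]$, and put $\tau:=4^{L+j}/M$. There is a polynomial $q_{\mathsf c}\neq0$ of degree less than $n$ such that
$$
\int_1^Tq_{\mathsf c}^2\,\bar a\,\dif t\leq\frac CM\int_0^1q_{\mathsf c}^2\,\bar a\,\dif t
$$
for every $T\in[1,\tau]$ that lies in the interval whose subdivision produced $\mathsf c$.
\end{lemma}

\begin{proof}
Let $m:=2^L$ and $\ell:=\tau/m^2=4^j/M\geq16$. Define $q=q_{\mathsf c}$ through the Fej\'er kernel:
$$
q(\tau\sin^2\phi):=\Big(\frac{\sin m\phi}{m\sin\phi}\Big)^2 .
$$
This polynomial has degree $m-1$, $q(0)=1$, and $0\leq q(t)\leq1\wedge(\ell/t)$ on $[0,\tau]$. By Markov's inequality $|q'|\leq2/\ell$ there. So $\int_0^1q^2\bar a\,\dif t\geq\alpha_k/2$, where $k$ is the number of $\mathsf c$. We split $\alpha_k^{-1}\int_1^Tq^2\bar a\,\dif t$ into three parts.

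The later cells $k'$ of the same half period with $v(k')=i\leq j$ start at positive multiples of $4^i$. They contribute at most
$$
\sum_{i\leq j}8^{i-j}4^{-i}\int_0^\infty\big(1\wedge(\ell/t)\big)^2\dif t\leq4/M .
$$
Those with $v(k')=i>j$ start at points of $t_i+4^i\mathbb N_0$, and $t_i\leq4^i$. By \eqref{mark} they contribute at most
$$
\sum_{i>j}8^{i-j}\cdot2\ell^2/t_i^2\lesssim M^{-2}\sum_{i>j}(8/9)^{i-j}\lesssim M^{-2}.
$$
The half period ends at time $t_L+1$. We have $\int_{t_L+1}^{t_L+1+u}\bar a\,\dif t\leq2\lceil u\rceil$, so the remaining times contribute at most $C\ell^2/(\alpha_kt_L)\lesssim M^{-2}(2/3)^{L-j}$.
\end{proof}

We say that $\mathsf c$ is \emph{alive} at the times $T$ covered by Lemma \ref{Shield}. Let $T\in\mathcal T$. The time $\tau$ equals $4^j/(2M)$ periods, and this number lies between $8$ and $4^L$. So in each generation and for each level $j$, at least $4^j/(4M)$ whole periods have all their cells marked at level $j$ alive at $T$. This makes at least $4^L/(8M)$ cells. Hence the number $\mathcal N_T$ of cells alive at $T$ satisfies
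\begin{equation}\label{count}
\mathcal N_T\geq G(L-j_0)\frac{4^L}{8M}\geq\frac cM\,Gn^2\log n .
\end{equation}

\subsection{The feedback}
Let $\phi_{\mathsf c,i}$ be independent and uniform on $[0,2\pi]$, and independent of $W$. Here $\mathsf c$ runs over the marked cells and $1\leq i\leq d$. Put $\delta:=1/12$. Return to the original time variable, and multiply $q_{\mathsf c}$ by a constant so that $\int_{\mathsf c}q_{\mathsf c}^2\bar a\,\dif t=\delta$. Define
$$
\theta_{\mathsf c,i}(t,x):=\phi_{\mathsf c,i}+\sum_{l=0}^{n-1}(-1)^lq_{\mathsf c}^{(l)}(t)\,x_{n-l,i}.
$$
Let $a(t,x)$ be the diagonal matrix with entries
$$
a^{ii}(t,x):=\bar a(t)\big(1-\tfrac12\cos\theta_{\mathsf c,i}(t,x)\big)
$$
when $t$ lies in a marked cell $\mathsf c$, and let $a(t,x):=\bar a(t)\I$ otherwise. For each value of the phases, $a$ is smooth and Lipschitz in $x$ and satisfies \eqref{Ell} with $\kappa=2n^2$. Let $X$ be the corresponding diffusion with $X_0=0$. From now on $\E$ and $\bP$ include the average over the phases.

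\begin{lemma}\label{Bias}
If $M$ is large enough and $\mathsf c$ is alive at $T$, then $\E\cos\theta_{\mathsf c,i}(T,X_T)\geq c_1:=\delta/32$.
\end{lemma}

\begin{proof}
Let $\theta_t:=\theta_{\mathsf c,i}(t,X_t)$. Since $q_{\mathsf c}^{(n)}=0$, the drift terms cancel and $\dif\theta_t=q_{\mathsf c}(t)\dif V^i_t$. Before the cell $\mathsf c$, the process $X$ does not depend on $\phi_{\mathsf c,i}$. So at the left end of $\mathsf c$, $\theta$ is uniform modulo $2\pi$. The bracket of $\theta$ grows by at most $\frac32\delta$ on $\mathsf c$. By It\^o's formula, $|\E\cos\theta_t|\leq\frac34\delta$ and $|\E\cos2\theta_t|\leq3\delta$ on $\mathsf c$. At the right end of $\mathsf c$ we thus have
$$
\E\cos\theta=\int_{\mathsf c}\Big(-\tfrac12\E\cos\theta_t+\tfrac14\E\cos^2\theta_t\Big)q_{\mathsf c}^2\bar a\,\dif t\geq\delta\big(\tfrac18-\tfrac34\delta\big)=\frac\delta{16}.
$$
By Lemma \ref{Shield}, the bracket grows by at most $C\delta/M$ between then and $T$. So $\E\cos\theta$ drops by at most $C\delta/M$, which is at most $\delta/32$ for $M$ large.
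\end{proof}

\begin{proof}[Proof of Theorem \ref{Low}]
For $T\in\mathcal T$ let $S(T,x)$ be the mean of $\cos\theta_{\mathsf c,i}(T,x)$ over the $d\mathcal N_T$ pairs $(\mathsf c,i)$ with $\mathsf c$ alive at $T$. Since $S\leq1$, Lemma \ref{Bias} gives $\bP(S(T,X_T)\geq c_1/2)\geq c_1/2$. Since $\int_0^1\bar a\,\dif t=1$, there is $R=R(n,d)$, independent of $G$, with $\bP(|X_T|>R)\leq c_1/4$. The set
$$
E:=\{(T,x):T\in\mathcal T,\ |x|\leq R,\ S(T,x)\geq c_1/2\}
$$
depends only on the phases, and
$$
\E\int_0^1\1_E(t,X_t)\dif t\geq c_14^{-G-1}.
$$
For fixed $(T,x)$, the cosines in $S(T,x)$ are independent and centered. Hoeffding's inequality and \eqref{count} give
$$
\E|E|\leq(2R)^{nd}\exp(-c_2G\,n^2d\log n)
$$
with an absolute constant $c_2>0$.

Suppose that \eqref{Kr} holds with one constant for all these diffusions. Apply it to $\1_E$ for each value of the phases, average, and use Jensen's inequality. We obtain
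$$
4^{-G}\leq C(n,d,p)\exp\big(-c_2G\,n^2d\log n/p\big)\qquad\text{for every }G\geq1 .
$$
Letting $G\to\infty$ gives $p\geq c_2n^2d\log n/\log4\geq c_0Q\log n$.
\end{proof}

\end{document}
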